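\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coroll}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title[Reifenberg flat spaces and Carnot groups]{Reifenberg flat spaces and intrinsic regular surfaces in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

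\begin{document}

\begin{abstract}
An intrinsic regular surface of a Carnot group resembles a homogeneous subgroup at every point and at every small scale. We prove that this property alone produces charts, with no defining equation, no splitting and no ambient group. Precisely, a complete metric space whose small balls are uniformly close to balls of homogeneous groups, taken from a compact family, is a topological manifold with bi-H\"older charts. This extends the theorems of Reifenberg and of Cheeger and Colding from Euclidean spaces to all Carnot groups. For Heisenberg models the charts define a contact structure and have exponents close to $1$. As a consequence of the general theorem, a complete doubling length space is a manifold as soon as every small ball is almost similar to the concentric ball of half the radius.
\end{abstract}

\maketitle

\section{Introduction}

The theory of rectifiable sets in a Carnot group $\G$ rests on a notion of regular surface, which has to replace that of $C^1$ submanifold. Two definitions have been studied in depth. One may ask that the surface is locally a non critical level set of a continuously Pansu differentiable map \cite{FSSC,Mag}. Alternatively, one may ask that it is locally the intrinsic graph of a uniformly intrinsically differentiable map between complementary subgroups. The two definitions agree for hypersurfaces of Heisenberg groups \cite{ASCV}. Di Donato \cite{DD} proved that, in every Carnot group, they agree for graphs with horizontal target; see also \cite{ADDL,CM}.

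Each definition carries an algebraic restriction. The tangent group of a level set is normal, and the tangent group of a graph has a complementary subgroup. A general homogeneous subgroup has neither property. Moreover, in the works above it is the complementary subgroup that provides the charts.

There is a third description, free from these restrictions. A set is \emph{Reifenberg flat} if in every small ball centred on it, of radius $r$, it is $\eps r$-close to a coset of a homogeneous subgroup. By a theorem of Kozhevnikov \cite[Theorem 3.3.5]{Koz}, used in \cite{DD}, non critical level sets of $\R^k$-valued maps are characterized by flatness with respect to vertical subgroups, with $\eps\to0$ as $r\to0$. Flatness makes sense for arbitrary subgroups. If closeness is measured in the Gromov--Hausdorff sense, it even makes sense without an ambient group. The problem studied here is whether flatness by itself gives a manifold.

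For Euclidean models the answer is classical. It is Reifenberg's topological disc theorem \cite{Rei} for subsets of $\R^N$, and the theorem of Cheeger and Colding \cite[Appendix 1]{CC} for abstract metric spaces; see also \cite{DT,FIKLN}. For non commutative models, the earlier results that we know concern level sets. Without a splitting, these are known to be manifolds in Heisenberg groups and when they are one dimensional, and to be locally connected in general \cite{LM,Koz}.

In Theorem \ref{main} we solve the problem for all homogeneous groups:
\begin{center}
\emph{a complete metric space which is $\eps$-flat with respect to a compact family\\ of homogeneous groups, with $\eps$ small, is a manifold with bi-H\"older charts.}
\end{center}
The model may change with the point and with the scale, and $\eps$ is not required to tend to zero. In Theorem \ref{stab} we prove that two such spaces are homeomorphic if they are close in the Gromov--Hausdorff distance. In Corollary \ref{subsets} we obtain Reifenberg's theorem in every Carnot group, for all homogeneous subgroups, whether or not they are normal or complemented.

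A further consequence has no group in its statement. In Corollary \ref{metric} we show that
\begin{center}
\emph{a complete doubling length space in which every ball $B(x,r)$, $r\le1$,\\ is almost similar to $B(x,r/2)$ is a manifold.}
\end{center}
The admissible error depends only on the doubling constant. Le Donne proved that a geodesic space with a doubling measure and unique tangents has Carnot tangents almost everywhere \cite{LD11}, and he characterized Carnot groups by homogeneity and self-similarity \cite{LD15}. We use the second result to identify the models. Theorem \ref{main} then supplies the step from the tangents to the topology of the space.

In Section 5 we restrict to Heisenberg models. We prove in Theorem \ref{heis} that the space is then a contact manifold, with charts which are bi-H\"older for the Heisenberg distance with exponents arbitrarily close to $1$. This fails for general models, already for regular surfaces of $\HH^1$ (Remark \ref{example}).

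The Euclidean proofs smooth the space at each scale and compose the almost isometric maps between consecutive smoothings. For a non commutative model these maps do not respect the horizontal distributions, and the dilations amplify the error from one scale to the next. We do not try to keep this error small. In Section 3 we place all the smoothings in a single manifold $Y$, locally modelled on $\G\times\R$, where the second variable is the logarithm of the inverse scale. On $Y$ there is a vector field pointing towards the small scales. Its flow expands all the directions tangent to the smoothings, because all the weights of $\G$ are positive, and this expansion survives the errors. In Section 4 we deduce that the trajectories are in bijection with the points of the space.

The manifold $Y$ is a smooth version of the hyperbolic fillings of \cite{BP}, modelled on the groups of Heintze \cite{Hei}. Gluing approximate charts through a Whitney-type embedding is a familiar device, see \cite{CC,FIKLN}. The idea of cutting out the glued manifold by a spectral projection is taken from \cite{FMN}. Section 5 uses Gray's deformation argument \cite{Gray}.

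\section{Notations and preliminary results}

\subsection{Homogeneous groups}
A \emph{homogeneous group} $\G$ is a space $\R^n$, $n\ge0$, endowed with the following data:
\begin{itemize}
\item integer weights $1\le\alpha_1\le\dots\le\alpha_n$, with the corresponding dilations $\delta_\lambda p=(\lambda^{\alpha_1}p_1,\dots,\lambda^{\alpha_n}p_n)$;
\item a Lie bracket for which the dilations are automorphisms, and the product given by the Campbell--Hausdorff formula;
\item a left invariant distance $d_\G$, inducing the Euclidean topology, such that $d_\G(\delta_\lambda p,\delta_\lambda q)=\lambda d_\G(p,q)$.
\end{itemize}
We write $\|p\|=d_\G(0,p)$, while $|\cdot|$ denotes Euclidean and Hilbert norms. The open and closed balls centred at $0$ are $B_\G(R)$ and $\bar B_\G(R)$.

The layer $V_j$ is spanned by the coordinates of weight $j$. If $V_1$ generates the Lie algebra, $\G$ is a \emph{Carnot group}. It is \emph{sub-Finsler} if moreover $d_\G$ is the Carnot--Carath\'eodory distance of a norm on $V_1$. It is a \emph{Heisenberg group} if $\G=V_1\oplus V_2$, $V_1\ne\{0\}$, $\dim V_2=1$ and the bracket is non degenerate on $V_1$.

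\begin{defi}
A family $\K$ of homogeneous groups is \emph{compact} if every sequence in $\K$ has a subsequence converging to an element of $\K$. Convergence means that the dimension and the weights are eventually constant, the structure constants converge, and the norms $\|\cdot\|$ converge locally uniformly.
\end{defi}

In a compact family the weights are bounded by some integer $\kappa\ge1$, and the norms $\|\cdot\|$ are uniformly bounded from above and from below on the Euclidean unit sphere. Hence, for each $R$, the balls $B_\G(R)$ are uniformly bounded and
\begin{equation}\label{box}
C^{-1}|p-q|\le d_\G(p,q)\le C|p-q|^{1/\kappa}\qquad\text{for }p,q\in B_\G(R),\ \G\in\K,
\end{equation}
with $C=C(\K,R)$.

\begin{lem}\label{families}
Up to isometry, each of the following classes is contained in a compact family:
\begin{enumerate}
\item the homogeneous subgroups of a given Carnot group, with the restricted distance;
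\item the sub-Finsler Carnot groups of dimension at most $N$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), identify each subgroup with some $\R^n$ through all its orthonormal bases adapted to the layers. These bases form a compact set.

For (2), let $\mathfrak f$ be the free nilpotent algebra of step $N$ over $\R^m$, $m\le N$, with a scalar product making the layers orthogonal. Consider the triples made of a norm on $\R^m$ between $|\cdot|$ and $\sqrt m\,|\cdot|$, a graded ideal $\mathfrak i\subset[\mathfrak f,\mathfrak f]$, and an adapted orthonormal basis of $\mathfrak i^\perp$. They form a compact set. By John's theorem, each group in (2) is isometric to one of the resulting quotients $\mathfrak f/\mathfrak i$. The structure constants depend continuously on the triple. So does the norm $\|p\|=\min_{z\in\mathfrak i}\|p+z\|_{\mathfrak f}$, since for bounded $p$ the minimum is attained in a bounded set.
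\end{proof}

We use two known results.

\begin{theorem}[see \cite{KLD}]\label{KL}
An isometry between connected nilpotent Lie groups, with left invariant distances inducing their topology, is the composition of a left translation and a Lie group isomorphism.
\end{theorem}

\begin{theorem}[see \cite{LD15}]\label{LD}
Let a locally compact geodesic metric space have a transitive isometry group, and admit a bijection which multiplies all distances by a constant different from $1$. Then it is isometric to a sub-Finsler Carnot group.
\end{theorem}

A \emph{similarity} of ratio $\lambda$ is a bijection which multiplies distances by $\lambda$.

\begin{lem}\label{sim}
A similarity between two groups of $\K$ is the composition of a left translation and a Lie algebra isomorphism commuting with the dilations. In particular it is a polynomial map of degree at most $\kappa$.
\end{lem}

\begin{proof}
After a translation and a dilation we have an isometry $L$ fixing $0$. By Theorem \ref{KL} it is a Lie algebra isomorphism. The linear maps $\delta_{1/\lambda}L\delta_\lambda$ are isometries for all $\lambda>0$, so they are uniformly bounded. Their block from the $i$-th to the $j$-th layer is $\lambda^{i-j}$ times that of $L$. Hence this block vanishes for $i\ne j$.
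\end{proof}

\subsection{Reifenberg flat spaces}
From now on a compact family $\K$ is fixed, and its weights are at most $\kappa$.

\begin{defi}
A metric space $(X,d)$ is \emph{$\eps$-flat at $(x,r)$} if there are $\G\in\K$ and a map $\phi:B(x,r)\to\G$, not necessarily continuous, such that $\phi(x)=0$,
\[
|d_\G(\phi(y),\phi(y'))-d(y,y')|\le\eps r\qquad\text{for all }y,y'\in B(x,r),
\]
and every point of $B_\G(r)$ is within distance $\eps r$ of the image of $\phi$.
\end{defi}

Our standing assumption concerns a space $X$ and a non empty subset $U\subset X$, possibly equal to $X$:
\begin{equation}\label{H}
\text{$X$ is complete, and $\eps$-flat at $(x,r)$ whenever $\dist(x,U)<1$ and $0<r\le1$.}
\end{equation}

\section{Smooth fillings}

The main result of this section is Proposition \ref{fill}. We parametrize scales by $r=e^{-t}$ and put
\[
\cW_a:=\{(x,t)\in X\times\R:\ \dist(x,U)<2^{-a},\ e^{-t}\le\eps^a\},\qquad a=1,2,3 .
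\]

\begin{prop}\label{fill}
There is $C_0=C_0(\K)$ with the following property. Let $R\ge4$ and $\eta\in(0,1)$, and assume \eqref{H} with $\eps$ small, depending on $\K,R,\eta$. Then there are a locally finite dimensional smooth submanifold $Y$ of a Hilbert space $\E$, a smooth function $\tau:Y\to\R$, a smooth vector field $Z$ on $Y$ and a map $\pi:Y\to X$ such that the following holds.

For each $(x,t)\in\cW_3$ there are $\G\in\K$ and a diffeomorphism $F$ from $B_\G(R)\times(-R,R)$ onto an open subset of $Y$ satisfying:
\begin{enumerate}
\item $\tau(F(g,s))=t+s$ and $F^*Z=\partial_s$;
\item $e^td(\pi F(0,0),x)\le\eta$ and
\[
\bigl|e^td(\pi F(g,s),\pi F(g',s'))-d_\G(g,g')\bigr|\le\eta ;
\]
\item the image of $F$ contains every $y\in Y$ such that $|\tau(y)-t|\le R-1$ and $e^td(\pi y,x)\le R-1$;
\item for $0\le s<R$, the map $g\mapsto F(\delta_{e^{-s}}g,s)$ is $C_0$-bi-Lipschitz from $(B_\G(3),|\cdot|)$ to $\E$.
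\end{enumerate}
\end{prop}

We call $F$ a \emph{chart of $Y$ at $(x,t)$}. The important point is that $C_0$ does not depend on $R$. Throughout the section $\eps$ is small, and constants depend only on $\K$ unless otherwise stated.

\subsection{The construction}
Let $\dist(x,U)<1$ and $r\le\sqrt\eps$. Apply flatness at $(x,r/\sqrt\eps)$ and compose with $\delta_{1/r}$. We obtain $\G\in\K$ and a map $\phi:B(x,r/\sqrt\eps)\to\G$ such that $\phi(x)=0$,
\[
|d_\G(\phi(y),\phi(y'))-d(y,y')/r|\le\sqrt\eps ,
\]
and the image is $\sqrt\eps$-dense in $B_\G(1/\sqrt\eps)$. We call $\phi$ a \emph{rough chart at $(x,r)$}.

For each integer $k$ with $e^{-k}\le\sqrt\eps$, choose a maximal $e^{-k}$-separated subset $N_k$ of $\{\dist(\cdot,U)<1\}$. Let $I$ be the set of pairs $i=(x_i,k_i)$ with $x_i\in N_{k_i}$, and put $r_i=e^{-k_i}$. For each $i\in I$ fix a rough chart $\phi_i$ at $(x_i,r_i)$, with values in $\G_i\equiv\R^{n_i}$.

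Let $\dist(x,U)<1$ and $e^{-t}\le\sqrt\eps$. Using a rough chart at $(x,e^{-t})$ and \eqref{box} we see that, for fixed $L$ and small $\eps$,
\begin{equation}\label{count}
\#\{i\in I:\ |k_i-t|\le L,\ d(x_i,x)\le Le^{-t}\}\le C(L).
\end{equation}

For each dimension $n$ fix $\chi\in C^\infty_c(\R^n\times\R,[0,1])$ such that, for some $R_0$ and all $\G\in\K$ of dimension $n$,
\[
\chi=1\ \text{ on }B_\G(10)\times[-2,2],\qquad \spt\chi\subset B_\G(R_0)\times(-R_0,R_0).
\]
Put $\zeta(p)=(\chi(p),\chi(p)p)$. Let $\E$ be the Hilbert sum of the \emph{blocks} $\R\times\R^{n_i+1}$, $i\in I$. We write $(a_i(y),b_i(y))$ for the $i$-th block of $y\in\E$. Define $\Psi:\cW_1\to\E$ by
\[
\Psi(x,t)_i:=\zeta(\phi_i(x),t-k_i),
\]
the block being zero if $x$ is outside the domain of $\phi_i$. By \eqref{count}, only boundedly many blocks of $\Psi(x,t)$ are non zero. By the maximality of $N_{\lceil t\rceil}$, one of them has $a_i=1$.

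The map $\Psi$ need not be continuous, so we replace it locally by smooth maps. We write $j\sim i$ if
\[
|k_i-k_j|\le2R_0+1\qquad\text{and}\qquad d(x_i,x_j)\le(R_0+1)(r_i+r_j).
\]
For $j\sim i$, let $A_{ji}:\R^{n_i}\to\R^{n_j}$ be a polynomial map of degree at most $\kappa$ which minimizes, up to an error $\eps$, the quantity
\begin{equation}\label{fit}
\sup_{x\in B(x_i,r_i)}|A_{ji}(\phi_i(x))-\phi_j(x)| .
\end{equation}
Comparison with the zero polynomial shows that $A_{ji}$ is bounded by a constant on $\phi_i(B(x_i,r_i))$. This set is almost dense in a fixed Euclidean ball, so the coefficients of $A_{ji}$ are uniformly bounded. Define $\Psi_i:\R^{n_i}\times\R\to\E$ by
\[
\Psi_i(g,s)_j:=\zeta(A_{ji}(g),s+k_i-k_j)\quad\text{if }j\sim i,\qquad \Psi_i(g,s)_j:=0\quad\text{otherwise.}
\]

Fix a smooth non decreasing function $\vartheta$ which is zero on $(-\infty,1/2]$ and positive on $(1/2,\infty)$. On the open $1/8$-neighbourhood of $\Psi(\cW_1)$ put
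\[
\theta_i:=\frac{\vartheta(a_i)}{\sum_j\vartheta(a_j)},\qquad
p_i:=\frac{b_i}{a_i}\ \text{ on }\{a_i>1/4\},\qquad
P:=\sum_i\theta_i\,\Psi_i\circ p_i .
\]
On each ball of radius $1/8$ centred on $\Psi(\cW_1)$, the map $P$ depends only on boundedly many blocks and takes values in boundedly many blocks. It is smooth, and its derivatives of each order are bounded by constants.

If the spectrum of $DP(y)$ does not meet the circle $|\lambda-1|=1/2$, let
\[
E(y):=\frac1{2\pi\mathrm i}\oint_{|\lambda-1|=1/2}(\lambda-DP(y))^{-1}\,d\lambda
\]
be the corresponding spectral projection. Let $\cS$ be the set of points $y$ at which $E(y)$ is defined and
\begin{equation}\label{eq}
(\mathrm{Id}-E(y))(y-P(y))=0 .
\end{equation}
For a constant $\varrho\in(0,1/40)$, to be fixed in Lemma \ref{graph}, we define
\[
Y:=\{y\in\cS:\ \dist(y,\Psi(\cW_2))<\varrho\}.
\]

\subsection{Limits}
Consider a sequence of spaces $X_\nu$ satisfying \eqref{H} with $\eps_\nu\to0$. For each of them make the choices above, and choose a \emph{base point} $(x_\nu,t_\nu)\in\cW_2$. We pass freely to subsequences, and we often omit the index $\nu$.

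Let $\phi_\nu$ be a rough chart at $(x_\nu,e^{-t_\nu})$. We may assume that its target converges to $\G\in\K$. A sequence $z_\nu=(x'_\nu,t'_\nu)$ is \emph{bounded} if $|t'_\nu-t_\nu|+e^{t_\nu}d(x'_\nu,x_\nu)$ is bounded. It \emph{tends to} $(g,s)\in\G\times\R$ if, in addition, $\phi_\nu(x'_\nu)\to g$ and $t'_\nu-t_\nu\to s$. Every point of $\G\times\R$ is such a limit. A bounded sequence is eventually in $\cW_1$, and it is eventually in $\cW_2$ if the base points are in $\cW_3$.

List the indices in increasing order of $|k_i-t_\nu|+e^{t_\nu}d(x_i,x_\nu)$. By \eqref{count}, this labels by natural numbers all the indices in a range which tends to infinity with $\nu$. Each label gives a bounded sequence, and each bounded range contains boundedly many labels. By a diagonal argument we may assume that the relation $j\sim i$ between any two labels is eventually constant and that, for each label $i\in\N$:
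\begin{itemize}
\item $k_i-t_\nu$ converges to a number $\sigma_i$;
\item the target of $\phi_i$ converges to a group of $\K$, again denoted by $\G_i$;
\item there is a similarity $A_i:\G\to\G_i$ of ratio $e^{\sigma_i}$ such that $\phi_i(x'_\nu)\to A_i(g)$ whenever $(x'_\nu,t_\nu)\to(g,0)$.
\end{itemize}
The last item is the Arzel\`a--Ascoli argument. The map $A_i$ is onto because the image of $\phi_i$ is asymptotically dense. Put
\[
\hat A_i(g,s):=(A_i(g),s-\sigma_i),\qquad
\Psi_\infty:=(\zeta\circ\hat A_i)_{i\in\N},\qquad \Sigma:=\Psi_\infty(\G\times\R).
\]
By Lemma \ref{sim}, $\Psi_\infty$ is smooth. All the convergences below take place, locally, in a fixed finite set of blocks. Clearly
\begin{equation}\label{convPsi}
z_\nu\to q\quad\Longrightarrow\quad\Psi(z_\nu)\to\Psi_\infty(q).
\end{equation}
By looking at a block where $a_i(\Psi(z_\nu))=1$ we also get
\begin{equation}\label{proper}
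z_\nu\text{ bounded and }|\Psi(z_\nu)-\Psi(z'_\nu)|<1\quad\Longrightarrow\quad z'_\nu\text{ bounded.}
\end{equation}

\begin{lem}\label{limit}
With the notations above:
\begin{enumerate}
\item $\Psi_\infty$ is an embedding, and the points of $\Sigma$ within distance $1/4$ of any given point form a compact set;
\item $P$ converges smoothly, on the $1/10$-neighbourhood of each compact subset of $\Sigma$, to a map $P_\infty$; for $m\in\Sigma$ we have $P_\infty(m)=m$, and $DP_\infty(m)$ is a projection onto $T_m\Sigma$;
\item for every $s\in\R$, the map $g\mapsto\Psi_\infty(\delta_{e^{-s}}g,s)$ is bi-Lipschitz on $(B_\G(3),|\cdot|)$, with a constant depending only on $\K$.
\end{enumerate}
\end{lem}

\begin{proof}
(Proof of 1) For each $q$ there is $i$ such that $\chi\circ\hat A_i=1$ near $q$. Where $p_i\circ\Psi_\infty$ is defined, it equals $\hat A_i$. Hence $\Psi_\infty$ is an injective immersion. If $|\Psi_\infty(q')-\Psi_\infty(q)|<1$, then $q'$ lies in the compact set $\hat A_i^{-1}(\spt\chi)$. The assertions follow.

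(Proof of 2) Let $j\sim i$. By Lemma \ref{sim}, $A_jA_i^{-1}$ is a polynomial of degree at most $\kappa$. So the minimum of \eqref{fit} tends to zero, and $A_{ji}\to A_jA_i^{-1}$. Therefore $\Psi_i$ converges smoothly to a map $\Psi_{i,\infty}$, and $P$ converges to $P_\infty=\sum_i\theta_i\Psi_{i,\infty}\circ p_i$.

If the $i$-th and the $j$-th block of $\Psi_\infty(q)$ are both non zero, then $j\sim i$. Hence $\Psi_{i,\infty}=\Psi_\infty\circ\hat A_i^{-1}$ on the open set $\{\chi>0\}$. It follows that $\Psi_{i,\infty}(p_i(m))=m$ for $m\in\Sigma\cap\spt\theta_i$, and so $P_\infty(m)=m$. Since $\sum_id\theta_i=0$,
\[
DP_\infty(m)=\sum_i\theta_i(m)\,D(\Psi_{i,\infty}\circ p_i)(m).
\]
This operator takes values in $T_m\Sigma$ and is the identity there.

(Proof of 3) Consider the indices $i$ whose block does not vanish identically along our map on the convex hull of $B_\G(3)$. By \eqref{count} there are boundedly many of them. For each one, the similarity $A_i\circ\delta_{e^{-s}}$ has ratio between $e^{-R_0}$ and $e^{R_0}$, and it moves $0$ by a bounded amount. By Lemma \ref{sim}, this similarity and its inverse are polynomials with uniformly bounded coefficients. This gives the upper Lipschitz bound.

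For the lower bound, choose $i$ with $0\le\sigma_i-s\le1$ and $\|A_i(0)\|\le1$. Since $1+3e<10$, the $i$-th block of our map on $B_\G(3)$ is $(1,A_i(\delta_{e^{-s}}g),s-\sigma_i)$.
\end{proof}

\begin{lem}\label{graph}
If $\varrho$ is small, depending only on $\K$, the following holds. There are diffeomorphisms $F^0_\nu$, from open sets exhausting $\G\times\R$ onto open subsets of $\cS_\nu$, which converge to $\Psi_\infty$ smoothly on compact sets. Moreover, let $y_\nu\in\cS_\nu$ satisfy $|y_\nu-\Psi(z_\nu)|\le2\varrho$, with $z_\nu$ bounded. Then $y_\nu=F^0_\nu(q_\nu)$ for large $\nu$, with $q_\nu$ bounded.
\end{lem}

\begin{proof}
Let $E_\infty$ be the spectral projection associated with $P_\infty$. By Lemma \ref{limit} (2), $E_\infty(m)=DP_\infty(m)$ for $m\in\Sigma$. The resolvent of this projection is bounded by a constant on the circle $|\lambda-1|=1/2$. So $E_\infty$ is defined, and uniformly Lipschitz, in a neighbourhood of $\Sigma$ of uniform size.

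Let $\dist(y,\Sigma)\le2\varrho$. Write $y=m+\xi$, with $m$ a nearest point of $\Sigma$, so that $\xi\perp T_m\Sigma$. The bounds on the derivatives of $P_\infty$ give
\[
(\mathrm{Id}-E_\infty(y))(y-P_\infty(y))=\xi-E_\infty(m)\xi+O(|\xi|^2).
\]
Since $E_\infty(m)\xi\in T_m\Sigma$, we have $|\xi-E_\infty(m)\xi|\ge|\xi|$. We can therefore fix $\varrho=\varrho(\K)$ so that
\begin{equation}\label{nozero}
\text{the solutions of the limit equation within $2\varrho$ of $\Sigma$ are the points of $\Sigma$.}
\end{equation}

The range of $E(y)$ is contained in that of $DP(y)$. Hence, near a compact subset of $\Sigma$, all the solutions of \eqref{eq} lie in a fixed finite sum of blocks, and we work in this finite dimensional space. For $m\in\Sigma$ and $\xi$ normal to $\Sigma$ at $m$, put $y=m+\xi$ and
\[
f_\nu(m,\xi):=(\mathrm{Id}-E_\infty(m))(\mathrm{Id}-E_\nu(y))(y-P_\nu(y))\in\ker E_\infty(m).
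\]
For $\xi$ small and $\nu$ large, the first factor is injective on the range of the second. So $f_\nu=0$ is equivalent to \eqref{eq}.

The maps $f_\nu$ converge smoothly to a map $f_\infty$ with $f_\infty(m,0)=0$. Its derivative in $\xi$ at $(m,0)$ is $\mathrm{Id}-E_\infty(m)$, which is an isomorphism from the normal space onto $\ker E_\infty(m)$. By the Implicit Function Theorem, in a fixed tubular neighbourhood of our compact set, $\cS_\nu$ is the graph of a normal field $\xi_\nu$ which tends smoothly to zero. Put $F^0_\nu=\Psi_\infty+\xi_\nu\circ\Psi_\infty$, and exhaust $\G\times\R$ by a diagonal argument.

Finally, let $y_\nu$ be as in the statement. It is a bounded sequence in a finite sum of blocks. By \eqref{convPsi} and \eqref{nozero}, all its limit points belong to $\Sigma$. So $y_\nu$ eventually lies in the tubular neighbourhood, and hence on the graph.
\end{proof}

\subsection{Proof of Proposition \ref{fill}}
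We split the proof in three steps.

\medskip\noindent\textbf{Step 1.} \emph{The manifold.}
Given $\eps_\nu\to0$ and any $y_\nu\in Y_\nu$, choose base points in $\cW_2$ with $|y_\nu-\Psi(x_\nu,t_\nu)|<\varrho$. By Lemma \ref{graph}, $Y_\nu$ is a smooth manifold near $y_\nu$ for large $\nu$. Moreover
\begin{equation}\label{convp}
p_i\circ F^0_\nu\to\hat A_i\qquad\text{smoothly on compact subsets of }\{\chi\circ\hat A_i>1/4\}.
\end{equation}
The sequence $y_\nu$ was arbitrary. So, for small $\eps$, $Y$ is a smooth manifold and each $p_i$ is a local diffeomorphism from $Y$ to $\R^{n_i+1}$ near $\spt\theta_i$.

Let $s_i$ be the last component of $p_i$. On $Y$ we put
\[
\tau:=\sum_i\theta_i\,(k_i+s_i),\qquad \tilde Z:=\sum_i\theta_i\,p_i^*\partial_s,\qquad Z:=\tilde Z/(\tilde Z\tau).
\]
By \eqref{convp}, $\tau\circ F^0_\nu-t_\nu\to s$ and $(F^0_\nu)^*\tilde Z\to\partial_s$. As before, it follows that $\tilde Z\tau>0$ on all of $Y$ for small $\eps$. Hence $Z$ is well defined, $Z\tau=1$, and $(F^0_\nu)^*Z\to\partial_s$ smoothly.

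\medskip\noindent\textbf{Step 2.} \emph{The projection.}
For $y\in Y$ choose $z(y)=(\pi(y),t(y))\in\cW_1$ such that
\[
|y-\Psi(z(y))|\le\dist(y,\Psi(\cW_1))+\eps\le2\varrho .
\]
If $\theta_i(y)\neq0$, then the $i$-th block of $\Psi(z(y))$ is non zero. Hence
\begin{equation}\label{taut}
|\tau(y)-t(y)|\le C .
\end{equation}
Let $y_\nu=F^0_\nu(q_\nu)\in Y_\nu$ with $q_\nu\to q$. By \eqref{convPsi}, $\dist(y_\nu,\Psi(\cW_1))\to0$, and so $\Psi(z(y_\nu))\to\Psi_\infty(q)$. By \eqref{proper}, $z(y_\nu)$ is bounded. Since $\Psi_\infty$ is injective,
\begin{equation}\label{convz}
z(y_\nu)\to q .
\end{equation}
In particular $|y-\Psi(z(y))|$ and $|\tau(y)-t(y)|$ tend to zero with $\eps$, uniformly on $Y$.

\medskip\noindent\textbf{Step 3.} \emph{The charts.}
Let $C_0$ be twice the constant of Lemma \ref{limit} (3). Suppose that the proposition fails for some $R$ and $\eta$. Then there are $\eps_\nu\to0$ and base points $(x_\nu,t_\nu)\in\cW_3$ at which no chart exists. By \eqref{convPsi}, $F^0_\nu$ maps each compact set into $Y_\nu$ for large $\nu$.

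By the Implicit Function Theorem there are functions $s_\nu$, tending smoothly to zero on compact subsets of $\G$, such that
\begin{equation}\label{slice}
\iota_\nu(g):=F^0_\nu(g,s_\nu(g))\qquad\text{satisfies}\qquad\tau\circ\iota_\nu=t_\nu .
\end{equation}
Let $\Phi_s$ be the flow of $Z$, and put $F_\nu(g,s):=\Phi_s(\iota_\nu(g))$. Since $(F^0_\nu)^*Z\to\partial_s$, the map $F_\nu$ is the composition of $F^0_\nu$ with a diffeomorphism which tends smoothly to the identity on compact sets.

Property (1) holds by construction. For large $\nu$, property (2) follows from \eqref{convz}. Property (4) follows from Lemma \ref{limit} (3) and the $C^1$ convergence of $F_\nu$ to $\Psi_\infty$.

To check (3), let $y_\nu\in Y_\nu$ satisfy the two inequalities in (3). By \eqref{taut}, $z(y_\nu)$ is bounded. By Lemma \ref{graph}, $y_\nu=F_\nu(q_\nu)$ with $q_\nu$ bounded. By \eqref{convz}, the limit points of $q_\nu$ lie in $\bar B_\G(R-1)\times[1-R,R-1]$. So $q_\nu\in B_\G(R)\times(-R,R)$ for large $\nu$.

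Thus $F_\nu$ is a chart at $(x_\nu,t_\nu)$ for large $\nu$, a contradiction.\qed

\section{Reifenberg flat spaces are manifolds}

The main result of the paper is the following.

\begin{theorem}\label{main}
Let $\K$ be a compact family of homogeneous groups with weights at most $\kappa$, and let $0<\gamma<1/(2\kappa)$. There are $\eps_0>0$ and $C\ge1$, depending only on $\K$ and $\gamma$, with the following property.

Assume \eqref{H} with $\eps\le\eps_0$. Then for each $x\in U$ and $0<r\le\eps^4$ there are $\G\in\K$ and a homeomorphism $h=h_{x,r}$ from $B_\G(1)$ onto an open subset of $X$ such that:
\begin{enumerate}
\item $B(x,(1-\gamma)r)\subset h(B_\G(1))\subset B(x,(1+\gamma)r)$, and
\[
|r^{-1}d(h(p),h(q))-d_\G(p,q)|\le\gamma\qquad\text{for all }p,q\in B_\G(1);
\]
\item for all $p,q\in B_\G(1)$,
\[
C^{-1}|p-q|^{1+\gamma}\le r^{-1}d(h(p),h(q))\le C|p-q|^{1/\kappa-\gamma};
\]
\item the transition maps $h_{x',r'}^{-1}\circ h_{x,r}$ are of class $C^\infty$.
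\end{enumerate}
In particular a neighbourhood of $U$ in $X$ is homeomorphic to a smooth manifold.
\end{theorem}

\begin{rem}
Up to $\gamma$, the exponents in (2) are those that exponential coordinates have on the models themselves, see \eqref{box}. For $\K=\{\R^n\}$ we have $\kappa=1$, and we recover the local form of the theorem of Cheeger and Colding.
\end{rem}

\begin{proof}
We use a notation which will allow us to repeat the argument in Section 5. Put
\[
u(y,y')=|y-y'|,\qquad u_\G(g,g')=|g-g'|,\qquad \beta=\kappa,\qquad c_1=1/2,\qquad C_1=C_0 .
\]
For $T\ge0$ we have
\begin{equation}\label{expand}
e^Tu_\G(g,g')\le u_\G(\delta_{e^T}g,\delta_{e^T}g')\le e^{\beta T}u_\G(g,g').
\end{equation}
By Proposition \ref{fill} (4), every chart $F$ of $Y$ satisfies
\begin{equation}\label{compare}
C_1^{-1}u_\G(g,g')\le u\bigl(F(\delta_{e^{-s}}g,s),F(\delta_{e^{-s}}g',s)\bigr)\le C_1u_\G(g,g')
\end{equation}
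whenever $0\le s<R$, $g,g'\in\bar B_\G(2)$ and $d_\G(g,g')\le2c_1$.

Choose $T\ge1$ with $C_1^2\le e^{\gamma T/2}$. This is possible because $C_1$ does not depend on $R$. Apply Proposition \ref{fill} with
\[
R=T+4,\qquad \eta=\gamma c_1e^{-T}/100 .
\]
Let $\Phi_s$ be the flow of $Z$, and put $t_0=4\log(1/\eps)$.

\medskip\noindent\textbf{Step 1.} \emph{The limit map.}
Let $y\in Y$ with $(\pi y,\tau(y))\in\cW_3$, and let $F$ be a chart at this point. By Proposition \ref{fill} (1)--(3), $y=F(g,0)$ with $\|g\|\le2\eta$. For $|s|\le1$ we have $\Phi_sy=F(g,s)$, and so
\begin{equation}\label{step}
d(\pi\Phi_sy,\pi y)\le\eta e^{-\tau(y)} .
\end{equation}
Suppose now that $\tau(y)\ge t_0$ and $\dist(\pi y,U)\le1/16$. Iterating \eqref{step}, we see that the forward trajectory of $y$ exists for all times and stays over $\cW_3$. Since $X$ is complete, the limit
\[
\Theta(y):=\lim_{s\to+\infty}\pi\Phi_sy
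\]
exists. It is constant along the trajectory, and at every point of the trajectory
\begin{equation}\label{close}
d(\Theta(y),\pi y)\le2\eta e^{-\tau(y)} .
\end{equation}
In the same way, if $m\in\N$ and $t:=\tau(y)-m\ge t_0$, then $\Phi_{-m}y$ exists and
\begin{equation}\label{back}
d(\pi\Phi_{-m}y,\pi y)\le\eta e^{-t}.
\end{equation}

Given $x\in U$ and $r=e^{-t}\le\eps^4$, take a chart $F$ at $(x,t)$ and define
\[
h(p):=\Theta(F(p,0)),\qquad p\in\bar B_\G(2).
\]
By \eqref{close} and Proposition \ref{fill} (2),
\begin{equation}\label{almost}
e^td(h(0),x)\le3\eta,\qquad |e^td(h(p),h(q))-d_\G(p,q)|\le5\eta .
\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{The H\"older estimates.}
Let $p,q\in\bar B_\G(2)$ and $\rho:=e^td(h(p),h(q))$. We claim that
\begin{equation}\label{holder}
C^{-1}\rho^{\beta+\gamma/2}\le u_\G(p,q)\le C\rho^{1-\gamma/2}.
\end{equation}
If $\rho>c_1$, then by \eqref{almost} and \eqref{box} all the terms are comparable with $1$. So assume $\rho\le c_1$, and put
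\[
y_m=\Phi_{mT}F(p,0),\qquad y'_m=\Phi_{mT}F(q,0),\qquad u_m=u(y_m,y'_m).
\]
By \eqref{almost} and \eqref{compare}, $u_0$ is comparable with $u_\G(p,q)$.

Let $F_m$ be a chart at $(\pi y_m,t+mT)$, with group $\G_m$. Suppose that $e^{mT}\rho\le c_1$. By \eqref{close}, $e^{t+mT}d(\pi y_m,\pi y'_m)$ differs from $e^{mT}\rho$ by at most $4\eta$. Hence $y_m=F_m(g_m,0)$ and $y'_m=F_m(g'_m,0)$, where
\begin{equation}\label{track}
\|g_m\|\le2\eta,\qquad |d_{\G_m}(g_m,g'_m)-e^{mT}\rho|\le5\eta .
\end{equation}

Suppose that also $e^{(m+1)T}\rho\le c_1$. By \eqref{track} and the choice of $\eta$, the points $\delta_{e^T}g_m$ and $\delta_{e^T}g'_m$ belong to $\bar B_{\G_m}(2)$ and are at distance at most $2c_1$. Moreover $y_{m+1}=F_m(g_m,T)$ and $y'_{m+1}=F_m(g'_m,T)$. Apply \eqref{compare} to $g_m,g'_m$ with $s=0$, and to the dilated points with $s=T$. Together with \eqref{expand} and the choice of $T$, this gives
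\begin{equation}\label{growth}
e^{(1-\gamma/2)T}u_m\le u_{m+1}\le e^{(\beta+\gamma/2)T}u_m .
\end{equation}

If $\rho=0$, then \eqref{growth} holds for all $m$, while $u_m$ is bounded by \eqref{track} and \eqref{compare}. So $u_0=0$.

If $\rho>0$, let $m$ be the largest integer with $e^{mT}\rho\le c_1$. By \eqref{track},
\[
c_1e^{-T}/2\le d_{\G_m}(g_m,g'_m)\le2c_1 .
\]
Hence $u_m$ is comparable with $1$, and $e^{-mT}$ is comparable with $\rho$, with constants depending only on $\K$ and $\gamma$. Iterating \eqref{growth} we get \eqref{holder}.

From \eqref{holder} we obtain
\begin{equation}\label{holder2}
C^{-1}u_\G(p,q)^{1+\gamma}\le\rho\le Cu_\G(p,q)^{1/\beta-\gamma}.
\end{equation}
This proves (2), and it shows that $h$ is a homeomorphism from $\bar B_\G(2)$ onto a compact set.

\medskip\noindent\textbf{Step 3.} \emph{The image of $h$.}
Let $x'\in B(x,3r/2)$ and $m\in\N$. Take a chart $F'$ at $(x',t+m)$, and put $y'=F'(0,0)$ and $y=\Phi_{-m}y'$. By \eqref{back}, $e^td(\pi y,x)\le3/2+2\eta$. Hence $y=F(g,0)$ with $\|g\|\le2$, and
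\[
d(h(g),x')=d(\Theta(y'),x')\le3\eta e^{-t-m}.
\]
Letting $m\to\infty$, we conclude that the compact set $h(\bar B_\G(2))$ contains $B(x,3r/2)$.

Now (1) follows from \eqref{almost}. The set $h(B_\G(1))$ is relatively open in $h(\bar B_\G(2))$ and is contained in $B(x,3r/2)$. So it is open in $X$.

\medskip\noindent\textbf{Step 4.} \emph{The transition maps.}
Let $h,h'$ come from charts $F,F'$ at levels $t\le t'$, and suppose that $h(p)=h'(p')$ with $p,p'$ in the unit balls. The points $y=\Phi_{t'-t}F(p,0)$ and $y'=F'(p',0)$ lie on the same level of $\tau$, and $\Theta(y)=\Theta(y')$. By \eqref{close}, $y=F'(p'',0)$ for some $p''$ with $\|p''\|\le2$. Since $h'$ is injective, $p''=p'$. Therefore
\begin{equation}\label{trans}
(h'^{-1}(h(p)),0)=F'^{-1}\bigl(\Phi_{t'-t}F(p,0)\bigr).
\end{equation}
The right hand side is a local diffeomorphism onto the slice $s=0$. This proves (3).
\end{proof}

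When $U=X$, Steps 2--4 show that $\Theta$ is a homeomorphism from the smooth manifold $\{\tau=t_0\}$ onto $X$. This manifold depends only on the geometry of $X$ at scales comparable with $e^{-t_0}$, and this gives the following stability result.

\begin{theorem}\label{stab}
Let $\K,\gamma$ be as in Theorem \ref{main}, and let $\eps$ be small. Let $X$ and $X'$ be complete, and $\eps$-flat at $(x,r)$ for all their points $x$ and all $r\le1$. Assume that they are subsets of a metric space, at Hausdorff distance at most $\eps^7$. Then there is a homeomorphism $f:X\to X'$ with $d(f(x),x)\le\eps^4$, such that $f$ and $f^{-1}$ are locally H\"older continuous with exponent $1/\kappa-2\gamma$.
\end{theorem}

\begin{proof}
Put $X''=X\cup X'$ and $k_1=\lceil5\log(1/\eps)\rceil$. We carry out the construction of Section 3 for $X$ and for $X'$, with the same data on the levels $k\le k_1$.

On these levels, we choose $N_k$ as a maximal separated subset of $X''$. We obtain rough charts on balls of $X''$ by composing those of $X$ with a map $X''\to X$ which moves points by at most $2\eps^7$. Their errors increase by $O(\eps^2)$. If $k_i,k_j\le k_1$, we define $A_{ji}$ by taking the supremum in \eqref{fit} over the ball of $X''$. All the remaining choices are made separately in $X$ and in $X'$.

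Section 3 uses only that the nets are separated and dense at their own scale, and that the rough charts have errors tending to $0$ and radii tending to $\infty$. So it applies, and it gives two fillings $Y$ and $Y'$.

Near the level $t_0$, the maps $P$ and $\tau$ involve only indices with $|k_i-t_0|\le C$. Hence they are the same in the two constructions. Let $y\in Y$ with $\tau(y)=t_0$. By Step 2 in the proof of Proposition \ref{fill}, $y=\Psi(z(y))+o(1)$ as $\eps\to0$. Replacing $\pi y$ with a point of $X'$ at distance at most $2\eps^7$ changes this vector by $o(1)$. So $y\in Y'$. By symmetry, the level sets $\{\tau=t_0\}$ of $Y$ and $Y'$ are the same manifold $M$.

By looking at a block with $a_i=1$, we see that the two projections satisfy $d(\pi y,\pi'y)=o(\eps^4)$ on $M$. Let $\Theta:M\to X$ and $\Theta':M\to X'$ be the limit maps, and put $f=\Theta'\circ\Theta^{-1}$. The bound on $d(f(x),x)$ follows from \eqref{close}. The H\"older continuity follows from \eqref{holder2}, because $(1/\kappa-\gamma)/(1+\gamma)\ge1/\kappa-2\gamma$.
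\end{proof}

We now return to surfaces in a Carnot group. Below, $\dist_H$ is the Hausdorff distance.

\begin{coroll}\label{subsets}
Let $\G$ be a Carnot group of step $\kappa$ and $0<\gamma<1/(2\kappa)$. There is $\eps=\eps(\G,\gamma)>0$ with the following property. Let $S\subset\G$ be closed, $x_0\in S$ and $r_0>0$. Assume that for all $x\in S\cap B(x_0,r_0)$ and $r\le r_0$ there is a homogeneous subgroup $\W=\W_{x,r}$ such that
\[
\dist_H\bigl(S\cap B(x,r),\,(x\cdot\W)\cap B(x,r)\bigr)\le\eps r .
\]
Then $S$ is a topological manifold near $x_0$. Precisely, a neighbourhood of $x_0$ in $S$ is parametrized by a ball of a homogeneous subgroup, with the estimates (1) and (2) of Theorem \ref{main}.
\end{coroll}

\begin{proof}
For $y\in S\cap B(x,r)$ choose $\phi(y)\in\W\cap B_\G(r)$ with $d_\G(x\cdot\phi(y),y)\le2\eps r$, and $\phi(x)=0$. This shows that $S$ is $4\eps$-flat at $(x,r)$ with respect to the family of Lemma \ref{families} (1). Apply Theorem \ref{main} to $X=(S,d_\G/r_0)$ and $U=\{x_0\}$.
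\end{proof}

By \cite[Theorem 3.3.5]{Koz}, the $k$-codimensional $\G$-regular surfaces of \cite{DD} are a special case, whether or not their tangent groups have a complement.

In the last result of this section no model is given in advance. A space is \emph{$D$-doubling} if each ball is covered by $D$ balls of half the radius. We denote by $\bar B(x,r)/r$ the closed ball, pointed at $x$ and with the distance $d/r$. We denote by $d_{GH}$ the pointed Gromov--Hausdorff distance.

\begin{coroll}\label{metric}
For every $D$ there is $\eps=\eps(D)>0$ with the following property. Let $X$ be a complete $D$-doubling length space such that
\begin{equation}\label{self}
d_{GH}\Bigl(\frac{\bar B(x,r)}{r},\frac{\bar B(x,r/2)}{r/2}\Bigr)\le\eps\qquad\text{for all }x\in X,\ 0<r\le1 .
\end{equation}
Then $X$ is locally bi-H\"older equivalent to a Euclidean space, and it is homeomorphic to a smooth manifold.
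\end{coroll}

\begin{proof}
Let $\K$ be the family of Lemma \ref{families} (2) for dimensions at most $\log_2D$, including the trivial group. Let $\eps_0$ be given by Theorem \ref{main}, for some fixed $\gamma$. We claim that, if $\eps$ is small, $X$ is $\eps_0$-flat at $(x,r)$ for all $x\in X$ and $r\le\eps$. The conclusion then follows from Theorem \ref{main} applied to $(X,d/\eps)$.

If the claim is false, there are spaces $X_\nu$ satisfying \eqref{self} with $\eps_\nu\to0$, which are not $\eps_0$-flat at some $(x_\nu,r_\nu)$ with $r_\nu\to0$. By Gromov's compactness theorem, a subsequence of $(X_\nu,d/r_\nu,x_\nu)$ converges to a proper geodesic space $(V,d,o)$. Its Hausdorff dimension is at most $\log_2D$.

Closed balls converge under limits of length spaces. So, for all $v\in V$ and $L>0$, the pointed spaces $\bar B(v,L)/L$ and $\bar B(v,L/2)/(L/2)$ are isometric. Letting $L\to\infty$ and using the Arzel\`a--Ascoli theorem, we obtain a similarity of $V$ of ratio $1/2$ which fixes $v$.

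Hence $(V,d,v)$ is isometric to $(V,2^{-j}d,v)$ for all $j\in\N$, and the same holds for $o$. In $(V,2^{-j}d)$ the distance between $v$ and $o$ tends to zero. So the proper pointed spaces $(V,d,v)$ and $(V,d,o)$ are at Gromov--Hausdorff distance zero, and they are isometric. Thus the isometry group of $V$ is transitive.

By Theorem \ref{LD}, $V$ is isometric to a group of $\K$. Then $X_\nu$ is $\eps_0$-flat at $(x_\nu,r_\nu)$ for large $\nu$, a contradiction.
\end{proof}

\begin{rem}
In particular, a complete doubling length space is a manifold if its rescalings $\bar B(x,r)/r$ converge as $r\to0$, uniformly in $x$. Uniformity cannot be dropped, since a tripod has a unique tangent at every point. The length assumption cannot be dropped either, as the $2$-adic integers show.
\end{rem}

\section{Spaces modelled on Heisenberg groups}

In this section all the groups of $\K$ are Heisenberg groups, with arbitrary homogeneous distances. The main example is $\K=\{\HH^n\}$. We denote by $\Delta_\G$ the left invariant distribution generated by $V_1$, which is a contact structure. We use the same symbol for the distribution that it induces on the slices of $\G\times\R$. In this case the estimates of Theorem \ref{main} can be sharpened, and they can be stated in terms of the distance of the model.

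\begin{theorem}\label{heis}
Let $\K$ be a compact family of Heisenberg groups and $0<\gamma<1/4$. Assume \eqref{H} with $\eps$ small, depending on $\K$ and $\gamma$. Then the maps $h=h_{x,r}$ of Theorem \ref{main} can be chosen so that the transition maps are contact diffeomorphisms and
\[
C^{-1}d_\G(p,q)^{1+\gamma}\le r^{-1}d(h(p),h(q))\le C\,d_\G(p,q)^{1-\gamma}\qquad\text{for all }p,q\in B_\G(1).
\]
Moreover, Theorem \ref{stab} holds with the exponent $1-2\gamma$.
\end{theorem}

The proof requires a refinement of the filling.

\begin{prop}\label{contact}
In Proposition \ref{fill} we can choose $Z$, the charts, and a smooth distribution $\Delta$ on $Y$, tangent to the level sets of $\tau$, so that $F^*\Delta=\Delta_\G$ for every chart $F$.
\end{prop}

\begin{proof}
For $y\in Y$ near $\spt\theta_i$, let $Q_i(y)$ be the orthogonal projection of $T_yY$ onto $p_i^*\Delta_{\G_i}$. Consider a sequence as in Section 3. By Lemma \ref{sim}, $\hat A_i$ maps $\Delta_\G$ to $\Delta_{\G_i}$. So, by \eqref{convp}, all the $Q_i$ converge smoothly to the same projection.

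Hence, for small $\eps$, the eigenvalues of the symmetric operator $\sum_i\theta_iQ_i$ are close to $0$ or to $1$. Take the sum of the eigenspaces of the eigenvalues close to $1$, and project it orthogonally onto $\ker d\tau$. This defines a smooth distribution $\Delta$, with $(F^0_\nu)^*\Delta\to\Delta_\G$ smoothly on compact sets. In particular, for small $\eps$, $\Delta$ is a contact structure on every level set of $\tau$.

Let $W$ be a section of $\Delta$. Since $Z\tau=1$ and $W\tau=0$, the field $[Z,W]$ is tangent to the level sets. Its class modulo $\Delta$ depends only on the value of $W$ at the point. The form $(W',W)\mapsto[W',W]\bmod\Delta$ is non degenerate on $\Delta$. So there is a unique smooth section $W_0$ of $\Delta$ such that
\[
[Z+W_0,\Delta]\subset\Delta .
\]
In the model $[\partial_s,\Delta_\G]\subset\Delta_\G$, and therefore $(F^0_\nu)^*W_0\to0$ smoothly. We replace $Z$ with $Z+W_0$. We still have $Z\tau=1$ and $(F^0_\nu)^*Z\to\partial_s$, and now the flow of $Z$ preserves $\Delta$.

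Next consider the maps $\iota_\nu$ of \eqref{slice}. We have $\Delta_\G=\ker\omega$ and $\iota_\nu^*\Delta=\ker\omega_\nu$, with $1$-forms $\omega_\nu\to\omega$. For $\lambda\in[0,1]$ put $\omega^\lambda=(1-\lambda)\omega+\lambda\omega_\nu$. On compact sets, and for large $\nu$, these are contact forms. Let $W^\lambda\in\ker\omega^\lambda$ be defined by
\[
d\omega^\lambda(W^\lambda,\cdot)=\omega-\omega_\nu\qquad\text{on }\ker\omega^\lambda .
\]
These fields tend smoothly to zero as $\nu\to\infty$. So their flow from $\lambda=0$ to $\lambda=1$ defines maps $\psi_\nu$ which tend smoothly to the identity on compact sets. By Cartan's formula, $\psi_\nu^*\omega_\nu$ is a multiple of $\omega$.

In Step 3 of the proof of Proposition \ref{fill} we now use $\iota_\nu\circ\psi_\nu$ in place of $\iota_\nu$. The argument is unchanged. The identity $F_\nu^*\Delta=\Delta_\G$ holds on the slice $s=0$, and the flow carries it to all the slices.
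\end{proof}

\begin{proof}[Proof of Theorem \ref{heis}]
For $y,y'$ on the same level of $\tau$, let $u(y,y')$ be the infimum of the lengths in $\E$ of the curves tangent to $\Delta$ which join them. Put $u_\G=d_\G$ and $\beta=1$. Then \eqref{expand} is an equality. We check \eqref{compare}, with constants $c_1\le1/2$ and $C_1$ depending only on $\K$.

Let $F$ be a chart and $0\le s<R$. The map $\iota(g)=F(\delta_{e^{-s}}g,s)$ is a diffeomorphism from $B_\G(3)$ onto an open subset of a level set. It sends $\Delta_\G$ to $\Delta$, and it is $C_0$-bi-Lipschitz for the Euclidean norm. On $B_\G(3)$, the Euclidean length of a horizontal curve is comparable with its Carnot--Carath\'eodory length. By the compactness of $\K$, the Carnot--Carath\'eodory distance is uniformly comparable with $d_\G$.

Let $g,g'\in\bar B_\G(2)$ with $d_\G(g,g')\le2c_1$. If $c_1$ is small, a Carnot--Carath\'eodory geodesic from $g$ to $g'$ stays in $B_\G(3)$. This gives the upper bound in \eqref{compare}.

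For the lower bound, take a curve tangent to $\Delta$ from $\iota(g)$ to $\iota(g')$. Either it is the image of a horizontal curve from $g$ to $g'$ in $\bar B_\G(5/2)$, or it begins with the image of a horizontal curve from $g$ to the sphere of radius $5/2$. In both cases its length is at least $C^{-1}d_\G(g,g')$.

The proof of Theorem \ref{main} now applies with these $u$, $u_\G$ and $\beta$, and \eqref{holder2} is the required estimate. Together with \eqref{box}, it also gives (2) of Theorem \ref{main}. The transition maps are contact by \eqref{trans} and Proposition \ref{contact}.

Finally, in the proof of Theorem \ref{stab} the two fillings induce the same distribution $\Delta$ on $M$, and hence the same distance $u$. By \eqref{compare} and \eqref{holder2}, $f$ and $f^{-1}$ are locally H\"older continuous with exponent $(1-\gamma)/(1+\gamma)\ge1-2\gamma$.
\end{proof}

\begin{rem}\label{example}
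The exponents of Theorem \ref{heis} cannot be reached for all homogeneous groups. The obstruction is the branching of characteristic curves, which Bigolin and Vittone \cite{BV} used to exclude bi-Lipschitz parametrizations.

Consider $\HH^1$ with coordinates $(x,y,z)$, the product with vertical term $\frac12(xy'-yx')$, and a rotationally invariant distance. Let $\W=\{x=0\}$, and let $S$ be the intrinsic graph over $\W$ of $\varphi(y,z)=|z|^{2/3}$. This function is locally little $1/2$-H\"older continuous. The curves
\[
s\mapsto\bigl(y+s,(z^{1/3}+s/3)^3\bigr)
\]
show that it is a broad* solution of $\partial_y\varphi+\varphi\,\partial_z\varphi=\frac23z^{1/3}$. By \cite{ASCV,DD}, $S$ is a regular surface. Hence it is locally $\eps$-flat at small scales, for every $\eps>0$, with the single model $\W$.

The curves $z=0$ and $z=y^3/27$ lift to two smooth horizontal curves in $S$, which meet only at the origin. Suppose that $f$ is an injective map from a neighbourhood of the origin in $S$ to $\W$, H\"older continuous with exponent $\alpha>1/2$. Along each of the two curves, the $z$-component of $f$ is H\"older continuous with exponent $2\alpha>1$, and so it is constant. Then $f$ embeds two crossing arcs in a line, which is impossible.

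We do not know for which Carnot groups, besides the Euclidean and the Heisenberg ones, the estimate of Theorem \ref{heis} holds.
\end{rem}

\end{document}
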